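\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{Nef divisors on varieties of globally $F$-regular type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{note}[thm]{Notation}
\newtheorem{exam}[thm]{Example}
\newtheorem*{pairs}{Pairs}
\newtheorem*{frob}{Frobenius splittings}
\newtheorem*{model}{Models}
\newtheorem*{slope}{Slopes}
\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}
\newtheorem{stepc}{Step}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

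\begin{document}

\begin{abstract}
We prove that every nef Cartier divisor on a normal complex projective variety of dense globally $F$-regular type is semi-ample.
This establishes, in every dimension, the basepoint-free theorem predicted by the question of Schwede and Smith whether such varieties are of Fano type.
The canonical divisor need not be $\mathbb{Q}$-Cartier, and no finite generation is assumed.
As an application, we give a criterion for a variety to be of Fano type.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

All varieties are integral and defined over an algebraically closed field.

Varieties of Fano type are among the best behaved objects of birational geometry.
Over $\mathbb{C}$, the basepoint-free theorem shows that every nef Cartier divisor on such a variety is semi-ample (see \cite{km}).
Thus the contractions of the variety can be read off from its nef cone.

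In positive characteristic, Smith \cite{smith} introduced globally $F$-regular varieties by a splitting condition on the Frobenius morphism.
Schwede and Smith \cite{ss} proved that these varieties are of Fano type, and that a complex variety of Fano type has globally $F$-regular reductions modulo almost all primes.
They asked whether, conversely, a complex projective variety with globally $F$-regular reductions is of Fano type (\cite[Question 7.1]{ss}).
The difficulty is that the boundary found modulo $p$ depends on $p$, and there is no evident way to lift it.
The answer is affirmative for surfaces (\cite{gt}, \cite{okawa}) and for Mori dream spaces (\cite{gost}).
Ajit and Apsley \cite{aa} recently gave criteria for Fano type that use lower bounds for $F$-signatures which are uniform in $p$.

An affirmative answer would imply that all nef divisors on these varieties are semi-ample.
This property is part of the definition of a Mori dream space, so it is an assumption in \cite{gost}.
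Our aim is to prove it in every dimension, without any uniformity in $p$.

\begin{thm}[=Theorem \ref{thmmain}]\label{thm1.1}
Let $X$ be a normal complex projective variety of dense globally $F$-regular type, and let $L$ be a nef Cartier divisor on $X$.
Then $L$ is semi-ample, and $H^{i}(X,\cO_{X}(L))=0$ for all $i>0$.
\end{thm}

There are two obstacles to a proof by reduction modulo $p$.
Firstly, we need basepoint-freeness in characteristic $p$ in all dimensions.
The theorems of \cite{keel} and \cite{bw} on adjoint divisors concern threefolds, and those of \cite{ctx} do not give semi-ampleness of arbitrary nef divisors.
We use the following statement, which also controls nef thresholds.

\begin{thm}[=Theorem \ref{thmgap}]\label{thm1.2}
Let $X$ be a globally $F$-regular projective variety, and let $A$ be a very ample divisor on $X$.
Then there is a positive integer $N$ such that any Cartier divisor $D$ for which $ND+A$ is ample is semi-ample.
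\end{thm}

Secondly, a nef divisor in characteristic zero can fail to be nef modulo infinitely many primes (see \cite{langer-fol}).
We show that almost all globally $F$-regular reductions are free of this problem.

\begin{thm}[=Theorem \ref{thmnef}]\label{thm1.3}
Let $L$ be a nef Cartier divisor on a normal complex projective variety $X$, and fix a model over $T$.
Then there is a dense open subset $U\subset T$ such that $L_{s}$ is nef for every closed point $s\in U$ at which $X_{s}$ is globally $F$-regular.
\end{thm}

Theorem \ref{thm1.2} is proved by counting dimensions in a Frobenius neighborhood of a base point.
The splittings needed for the count are produced as in the work of Aberbach and Leuschke \cite{al}.
Frobenius neighborhoods were used to study base points in \cite{ms}.

For Theorem \ref{thm1.3}, suppose that $L_{s}$ is not nef.
Then $-L_{s}$ is ample on a component $W$ of a fiber of some contraction.
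We consider ideals vanishing on $W$ whose degrees, and whose slopes along $W$, are bounded independently of $s$.
A Frobenius splitting turns any such ideal into another one with a smaller zero locus, and this cannot go on forever.
The construction is related to Schwede's $F$-adjunction \cite{schwede}, and the bound on degrees uses Castelnuovo--Mumford regularity as in \cite{keeler}.
The bound on slopes rests on methods of Miyaoka, Shepherd-Barron and Langer (\cite{sb1}, \cite{sb2}, \cite{langer}).
Slopes on globally $F$-regular varieties also play a role in the recent paper \cite{jlr} on rational chain connectedness.

We do not answer the question of Schwede and Smith in full.
Combining Theorem \ref{thm1.1} with the recently proved termination of the MMP with scaling, we obtain the following criterion.
The boundary in it is not required to be compatible with any Frobenius splitting.

\begin{thm}[=Theorem \ref{thmfano}]\label{thm1.4}
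A normal complex projective variety $X$ is of Fano type if and only if
\begin{itemize}
\item
$X$ is of dense globally $F$-regular type, and
\item
there is a klt pair $(X,B)$ such that $-(K_{X}+B)$ is nef.
\end{itemize}
\end{thm}

Section \ref{sec2} fixes notation and gives an estimate for slopes.
Section \ref{sec3} contains the proof of Theorem \ref{thm1.2}.
Theorem \ref{thm1.3} and Theorem \ref{thm1.1} are proved in Section \ref{sec4}.
Section \ref{sec5} treats Theorem \ref{thm1.4}, and it is the only section that uses the minimal model program.

\section{Preliminaries}\label{sec2}

\subsection{Definitions}
We use the following conventions.

\begin{pairs}
A {\em pair} $(X,B)$ is a normal variety $X$ with an effective $\mathbb{Q}$-divisor $B$ such that $K_{X}+B$ is $\mathbb{Q}$-Cartier.
For klt and lc pairs we refer to \cite{km}.
A normal projective variety $X$ is {\em of Fano type} if there is a klt pair $(X,B)$ with $-(K_{X}+B)$ ample.
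\end{pairs}

\begin{frob}
The letter $k$ denotes an algebraically closed field of characteristic $p>0$, and $F$ is the absolute Frobenius morphism.
We always write $q=p^{e}$.
For an ideal $I$, the ideal generated by the $q$-th powers of its elements is $I^{[q]}$.

A variety $X$ over $k$ is {\em $F$-split} if $\cO_{X}\to F_{*}\cO_{X}$ splits.
A normal projective variety $X$ over $k$ is {\em globally $F$-regular} if for every effective Weil divisor $D$ there is $e>0$ such that $\cO_{X}\to F^{e}_{*}\cO_{X}(D)$ splits.
Such a variety is $F$-split.
\end{frob}

\begin{model}
Let $X$ be a normal complex projective variety with finitely many Cartier divisors.
A {\em model} is a flat projective scheme over $T={\rm Spec}\,R$, with line bundles, whose base change to $\mathbb{C}$ gives these data.
Here $R\subset\mathbb{C}$ is a finitely generated $\mathbb{Z}$-algebra, and all geometric fibers are required to be normal varieties.
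For a closed point $s\in T$, we write $X_{s}$ for the {\em geometric} fiber and $L_{s}$ for the divisor class induced by $L$.

We say that $X$ is {\em of dense globally $F$-regular type} if $X_{s}$ is globally $F$-regular for a dense set of closed points $s$.
This does not depend on the model.
One gets the same notion from the fibers over the finite residue fields.
\end{model}

\begin{slope}
Let $V$ be a normal projective variety of dimension $d\geq1$ over $k$, and let $M$ be an ample Cartier divisor on $V$.
For a nonzero torsion-free sheaf $\cE$, we put
$$\mu(\cE)=\frac{c_{1}(\cE)\cdot M^{d-1}}{{\rm rank}(\cE)\,M^{d}},$$
so that $\mu(\cO_{V}(M))=1$.
The largest slope of a nonzero subsheaf of $\cE$ is $\mu_{\max}(\cE)$.
For an arbitrary coherent sheaf $\cE$, let $\mu_{\min}(\cE)$ be the smallest slope of a nonzero torsion-free quotient, and put
$$\lambda(\cE)=\lim_{e\to\infty}\frac{\mu_{\min}(F^{e*}\cE)}{p^{e}}.$$
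Both numbers are $+\infty$ if $\cE$ is torsion.
The sequence is non-increasing.
It is bounded below because some twist of $\cE$ is globally generated.
Thus $-\infty<\lambda(\cE)\leq\mu_{\min}(\cE)$ and $\lambda(F^{*}\cE)=p\lambda(\cE)$.
These invariants are not affected by torsion or by closed subsets of codimension at least two.
\end{slope}

\subsection{Results on Frobenius splittings and slopes}
We quote two theorems and prove two lemmas.

\begin{thm}\label{thmknown}
Let $X$ be a globally $F$-regular projective variety.
\begin{enumerate}
\item[(1)]
If $L$ is a nef Cartier divisor, then $H^{i}(X,\cO_{X}(L))=0$ for $i>0$ {\rm (\cite[Section 4]{smith})}.
\item[(2)]
$X$ is of Fano type {\rm (\cite[Theorem 1.1]{ss})}.
\item[(3)]
If $X\dashrightarrow X'$ is a birational map to a normal projective variety whose inverse contracts no divisor, then $X'$ is globally $F$-regular {\rm (\cite[Section 2]{gost})}.
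\end{enumerate}
\end{thm}

\begin{thm}[{\cite{mm}, \cite[Theorem II.5.8]{kollar}}]\label{thmmm}
Let $V$ be a normal projective variety of dimension $d\geq1$, and let $M$ be an ample Cartier divisor.
Then $-K_{V}\cdot M^{d-1}\leq 2d\,M^{d}$.
\end{thm}

Indeed, if the left hand side is positive, we apply bend and break to a general complete intersection curve, which lies in the smooth locus.
We get a rational curve $\Gamma$ with $1\leq M\cdot\Gamma\leq 2d\,M^{d}/(-K_{V}\cdot M^{d-1})$.

\begin{lem}\label{lemslope}
Let $\cE$, $\cE'$ and $\cE''$ be coherent sheaves on $V$.
\begin{enumerate}
\item[(i)]
If there is a generically surjective map $\cE\to\cE'$, then $\lambda(\cE')\geq\lambda(\cE)$.
\item[(ii)]
If $\cE'\to\cE\to\cE''\to0$ is exact, then $\lambda(\cE)\geq\min\{\lambda(\cE'),\lambda(\cE'')\}$.
\item[(iii)]
$\lambda(\cE\otimes\cE')\geq\lambda(\cE)+\lambda(\cE')$.
\end{enumerate}
\end{lem}

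\begin{proof}
Statements (i) and (ii) hold for $\mu_{\min}$, because degrees are additive and torsion sheaves have non-negative degree.
They pass to $\lambda$ since $F^{*}$ is right exact.

For (iii), take a separable alteration $g\colon V'\to V$ with $V'$ smooth and projective (\cite{dejong}), and compute normalized slopes on $V'$ with the nef and big divisor $g^{*}M$.
Divisors contracted by $g$ have degree zero.
Hence Galois descent of the Harder--Narasimhan filtration shows that $g^{*}$ preserves $\mu_{\min}$, and so it preserves $\lambda$.
On $V'$, any sufficiently high Frobenius pullback of a torsion-free sheaf has strongly semistable Harder--Narasimhan factors (\cite[Theorem 2.7]{langer}).
Moreover, a tensor product of strongly semistable sheaves is strongly semistable modulo torsion (\cite{rr}, \cite[Section 6]{langer}).
These two facts and (ii) give (iii).
\end{proof}

In the next lemma, the bound depends only on the dimension.
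The first step of its proof follows \cite{sb2} and \cite{langer}.
The second step is Miyaoka's argument with foliations (see \cite{sb1} and \cite{langer-fol}).

\begin{lem}\label{lemcotangent}
Suppose that $p>10d^{2}$ and $K_{V}\cdot M^{d-1}\leq0$.
Then, for every coherent sheaf $\cE$ on $V$ and every $e>0$, we have
$$\lambda(F^{e}_{*}\cE)\geq\frac{\lambda(\cE)}{q}-5d^{2}.$$
\end{lem}

\begin{proof}
We may discard closed subsets of codimension two when computing slopes.
So we treat $V$ as smooth and torsion-free sheaves as locally free.
Put $\mu_{0}=\mu_{\max}(T_{V})$ and $\Lambda=\max\{0,-\lambda(T_{V})\}$.
Since $T_{V}$ has non-negative degree, we have $\mu_{0}\geq0$ and $\mu_{\min}(T_{V})\geq-(d-1)\mu_{0}$.

\begin{stepa}
Let $\alpha_{r}$ be the supremum of $\mu_{\min}(\cH)-\lambda(\cH)$ over all nonzero torsion-free sheaves $\cH$ of rank at most $r$.
We show that $\alpha_{d}\leq\mu_{0}/5$.

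Clearly $\alpha_{1}=0$.
Let $2\leq r\leq d$, and assume $\alpha_{r-1}\leq\Lambda/(5d)$.
Take a semistable sheaf $\cH$ of rank at most $r$.
Let $\cH_{1}\subset\cH_{2}\subset\cdots$ be the Harder--Narasimhan filtration of $F^{*}\cH$, with slopes $\mu_{1}>\mu_{2}>\cdots$.
By Cartier descent, no proper term $\cH_{j}$ is preserved by the canonical connection.
So there is a nonzero map $\cH_{j}\otimes T_{V}\to F^{*}\cH/\cH_{j}$.
Lemma \ref{lemslope} (iii) gives
$$\mu_{j+1}\geq\lambda(\cH_{j})+\lambda(T_{V})\geq\mu_{j}-\alpha_{r-1}-\Lambda.$$
It follows that
$$\mu_{\min}(F^{*}\cH)\geq p\,\mu_{\min}(\cH)-r(\alpha_{r-1}+\Lambda).$$
By passing to Harder--Narasimhan factors, we see that this holds for every $\cH$ of rank at most $r$.
Iterating it and using $p-1\geq10d^{2}$, we obtain
$$\alpha_{r}\leq\frac{r(\alpha_{r-1}+\Lambda)}{p-1}\leq\frac{\Lambda}{5d}.$$
By induction, $5d\alpha_{d}\leq\Lambda\leq(d-1)\mu_{0}+\alpha_{d}$.
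Hence $\alpha_{d}\leq\mu_{0}/5$.
\end{stepa}

\begin{stepa}
We show that $\lambda(\Omega_{V})\geq-5d$.

Since $\lambda(\Omega_{V})\geq-\mu_{0}-\alpha_{d}\geq-6\mu_{0}/5$, it is enough to prove $\mu_{0}\leq4d$.
Assume $\mu_{0}>0$, and let $\cF\subset T_{V}$ be the maximal subsheaf of slope $\mu_{0}$.
Then $\lambda(\cF)\geq4\mu_{0}/5$.
Thus $\lambda(\cF\otimes\cF)$ and $\lambda(F^{*}\cF)$ exceed $\mu_{0}$, and neither sheaf has a nonzero map to $T_{V}/\cF$.
So $\cF$ is closed under brackets and $p$-th powers.

Let $\rho\colon V\to Y$ be the quotient by $\cF$.
The variety $Y$ is normal and projective, and
$$\rho^{*}K_{Y}\sim K_{V}-(p-1)c_{1}(\cF)$$
by \cite{ekedahl}.
The Frobenius morphism factors through $\rho$, so there is an ample Cartier divisor $M_{Y}$ with $\rho^{*}M_{Y}\sim pM$.
By Theorem \ref{thmmm},
$$2d\geq\frac{-K_{Y}\cdot M_{Y}^{d-1}}{M_{Y}^{d}}
=\frac{(-K_{V}+(p-1)c_{1}(\cF))\cdot M^{d-1}}{p\,M^{d}}
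\geq\frac{p-1}{p}\mu_{0}.$$
Therefore $\mu_{0}\leq4d$.
\end{stepa}

\begin{stepa}
Consider the fiber product of $F^{e}\colon V\to V$ with itself.
The powers of the ideal of its diagonal filter $F^{e*}F^{e}_{*}\cE$.
The graded pieces are quotients of $\cE\otimes\Omega_{V}^{\otimes j}$ with $0\leq j\leq d(q-1)$.
By Lemma \ref{lemslope} and the previous step,
$$q\lambda(F^{e}_{*}\cE)=\lambda(F^{e*}F^{e}_{*}\cE)\geq\lambda(\cE)-5d^{2}q.$$
\end{stepa}
Dividing by $q$ gives the lemma.
\end{proof}

\section{A basepoint-free theorem in positive characteristic}\label{sec3}

In this section, $X$ is a globally $F$-regular projective variety of dimension $n\geq1$ over $k$, and $A$ is a very ample divisor.
We fix a finite separable morphism $h\colon X\to\mathbb{P}^{n}$ given by general sections $x_{0},\dots,x_{n}$ of $A$.

The following lemma is a graded form of the argument of \cite{al}.

\begin{lem}\label{lemsplit}
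There is $\beta>0$ with the following property.
For all $e\gg0$, all integers $0\leq a<\beta q$ and all nonzero $\sigma\in H^{0}(X,\cO_{X}(aA))$, there is a map $\psi\colon F^{e}_{*}\cO_{X}(aA)\to\cO_{X}$ with $\psi(\sigma)=1$.
\end{lem}

\begin{proof}
Put $S=\bigoplus_{a\geq0}H^{0}(X,\cO_{X}(aA))$ and $P=k[x_{0},\dots,x_{n}]$.
By \cite[Lemmas 6.4 and 6.5]{hh}, there is a nonzero homogeneous element $c\in P$ such that
$$c\,S^{1/q}\subset S[P^{1/q}]\simeq S\otimes_{P}P^{1/q}$$
for all $q$.
The right hand side is a free $S$-module on the monomials $x^{\gamma/q}$ with $0\leq\gamma_{i}<q$.

Let $0\neq\sigma\in S_{a}$ with $a<q$.
Some coordinate $\sigma'$ of $c\,\sigma^{1/q}$ in this basis is nonzero.
Its degree $a'$ is an integer not exceeding $\deg c+a/q$, so $a'\leq\deg c$.
The coordinate map is homogeneous.
It therefore induces a map $F^{e}_{*}\cO_{X}(aA)\to\cO_{X}(a'A)$ sending $\sigma$ to $\sigma'$.

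For fixed $a'$, consider the subspace of $S_{a'}$ killed by all maps $F^{e}_{*}\cO_{X}(a'A)\to\cO_{X}$.
These subspaces decrease with $e$ since $X$ is $F$-split.
Their intersection is zero since $X$ is globally $F$-regular.
So there is $e_{0}$ for which they vanish for all $a'\leq\deg c$.
By composition, $\sigma$ is sent to $1$ by a map $F^{e+e_{0}}_{*}\cO_{X}(aA)\to\cO_{X}$.
Thus we can take $\beta=p^{-e_{0}}$.
\end{proof}

\begin{thm}\label{thmgap}
There is a positive integer $N$ such that any Cartier divisor $D$ on $X$ for which $ND+A$ is ample is semi-ample.
In particular, all nef Cartier divisors on $X$ are semi-ample.
\end{thm}

\begin{proof}
Choose $r$ such that every stalk of $h_{*}\cO_{X}$ has at most $r$ generators.
Take $\beta$ as in Lemma \ref{lemsplit}, and choose $N$ with
\begin{equation}\label{eqN}
\Bigl(\frac{\beta N}{4}-1\Bigr)\frac{(\beta/2)^{n}}{n!}>r.
\end{equation}
Suppose that $ND+A$ is ample and $D$ is not semi-ample.
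Then there is a closed point $y$ at which all sections of $mD$ vanish for all $m\geq1$.

Take $e\gg0$ and put $\mathcal{B}=\cO_{X,y}/\fm_{y}^{[q]}$.
By the choice of $r$, we have $\dim_{k}\mathcal{B}\leq rq^{n}$.
We fix trivializations of $\cO_{X}(A)$ and $\cO_{X}(D)$ at $y$.
Let $E(m,a)\subset\mathcal{B}$ be the image of $H^{0}(X,\cO_{X}(mqD+aA))$, and put
$$U(a)=\sum_{m\geq1}E(m,a).$$

We claim that $H^{0}(X,\cO_{X}(aA))\to\mathcal{B}/U(a)$ is injective for $0\leq a<\beta q$.
Given a nonzero section $\sigma$, choose $\psi$ as in Lemma \ref{lemsplit}.
Applying $\psi$ and evaluating at $y$ defines an additive map $\ell\colon\mathcal{B}\to k$ with $\ell(\sigma)=1$.
After twisting by $\cO_{X}(mD)$, the map $\psi$ sends global sections of $mqD+aA$ to global sections of $mD$.
These vanish at $y$ when $m\geq1$.
So $\ell(U(a))=0$, and the claim follows.

Put $b=\lceil q/N\rceil$.
Since $ND+A$ is ample and $e\gg0$, the divisor $qD+bA$ is basepoint-free.
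Pick a section of it that does not vanish at $y$.
Multiplication by this section is injective on $\mathcal{B}$, and it maps $E(0,a)+U(a)$ into $U(a+b)$.
The claim now gives
$$\dim U(a+b)\geq\dim U(a)+h^{0}(X,\cO_{X}(aA))\geq\dim U(a)+\frac{a^{n}}{n!}$$
for $0\leq a<\beta q$.

We add these inequalities over the multiples $a$ of $b$ in $[0,\beta q)$.
Since $b\leq2q/N$, at least $\beta N/4-1$ of these multiples satisfy $a\geq\beta q/2$.
Hence
$$rq^{n}\geq\dim\mathcal{B}\geq\Bigl(\frac{\beta N}{4}-1\Bigr)\frac{(\beta q/2)^{n}}{n!},$$
which contradicts \eqref{eqN}.
\end{proof}

\begin{cor}\label{corthreshold}
Let $L$ be a Cartier divisor on $X$ which is not nef, and let $t>0$ be the smallest real number such that $L+tA$ is nef.
Then $t$ is rational, and $L+tA$ is semi-ample.
The induced contraction has a fiber of positive dimension.
\end{cor}

\begin{proof}
If $t$ is irrational, there are integers $m>0$ and $l$ with $0<mt-l<1/N$.
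Then $N(mL+lA)+A$ is ample, so $mL+lA$ is nef by Theorem \ref{thmgap}.
This contradicts $l/m<t$.
So $t$ is rational, and $L+tA$ is semi-ample by the same theorem.
The last assertion holds because $L+tA$ is not ample.
\end{proof}

\section{Reduction of nef divisors}\label{sec4}

We now prove Theorem \ref{thm1.3} and deduce Theorem \ref{thm1.1}.
We first extend Lemma \ref{lemcotangent} to sheaves defined around a component of a fiber.

\begin{note}\label{notefiber}
Let $X$ be an $F$-split projective variety of dimension $n$ over $k$, where $p>10n^{2}$.
Let $\pi\colon X\to X'$ be a morphism to a projective variety.
Let $W$ be a positive-dimensional irreducible component of the fiber over a closed point $x'$.
We write $I$ for the ideal of $W$ and $\eta$ for its generic point.

Let $V$ be the normalization of $W$, with its morphism $\nu\colon V\to X$.
Fix an ample Cartier divisor $M$ on $V$.
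For a coherent sheaf $\cG$ on $X$, we put
$$\lambda(\cG):=\lambda(\nu^{*}\cG).$$
Lemma \ref{lemslope} holds for sheaves on $X$, where in (i) we require surjectivity at $\eta$.
We will often use three consequences of the definition and that lemma.
\begin{itemize}
\item
$\lambda(J_{1}J_{2})\geq\lambda(J_{1})+\lambda(J_{2})$ and $\lambda(J_{1}+J_{2})\geq\min\{\lambda(J_{1}),\lambda(J_{2})\}$ for ideals $J_{1}$, $J_{2}$.
\item
If $\lambda(\cG)>0$, then every map $\cG\to\cO_{W}$ is zero.
Indeed, a nonzero map is surjective at $\eta$, and $\lambda(\cO_{W})=0$.
\item
$\lambda(\nu_{*}\cE)=\lambda(\cE)$ for a coherent sheaf $\cE$ on $V$.
Indeed, $\nu^{*}\nu_{*}\cE\to\cE$ is surjective with torsion kernel.
\end{itemize}
\end{note}

\begin{lem}\label{lempush}
In the setting of Notation \ref{notefiber}, there is a real number $c$ such that
$$\lambda(F^{e}_{*}\cG)\geq\frac{\lambda(\cG)-c}{q}-5n^{2}$$
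for all coherent sheaves $\cG$ on $X$ and all $e>0$.
\end{lem}

\begin{proof}
We reduce the statement to Lemma \ref{lemcotangent}.

\begin{stepb}\label{stepfilt}
We find $c$, independent of $\cG$ and $e$, such that $\cG/I^{[q]}\cG$ has a finite filtration with the following property.
For each graded piece $\cQ$, there is a coherent sheaf $\cE$ on $V$ with $\lambda(\cE)\geq\lambda(\cG)-c$ and a map $\nu_{*}\cE\to\cQ$ which is surjective at $\eta$.

Put $\fn=\fm_{x'}\cO_{X}\subset I$.
This is a quotient of $\pi^{*}\fm_{x'}$, whose pullback to $V$ is a trivial bundle.
So $\lambda(\fn)\geq0$.
Since $W$ is a component of the fiber, there is $b_{0}>0$ with $I^{b_{0}}\subset\fn$ at $\eta$.
Consider the subsheaves
$$\cG_{a,b}=(I^{b}\fn^{a}+\fn^{a+1})\cG\qquad(a\geq0,\ 0\leq b\leq b_{0})$$
in lexicographic order.
Their images in $\cG/I^{[q]}\cG$ form a finite decreasing filtration.

The quotient $\cG_{a,b_{0}}/\cG_{a+1,0}$ vanishes at $\eta$, and for it we take $\cE=0$.
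For $b<b_{0}$, the sheaf $\cG_{a,b}/\cG_{a,b+1}$ is a quotient of $\cO_{W}\otimes\cH$, where $\cH=I^{\otimes b}\otimes\fn^{\otimes a}\otimes\cG$.
Let $\mathfrak{c}\subset\cO_{V}$ be the conductor, and take $\cE=\mathfrak{c}\otimes\nu^{*}\cH$.
The map $\nu_{*}\cE=\nu_{*}\mathfrak{c}\otimes\cH\to\cO_{W}\otimes\cH$ is surjective at $\eta$, and
$$\lambda(\cE)\geq\lambda(\cG)+\lambda(\mathfrak{c})+b_{0}\min\{0,\lambda(I)\}.$$
This gives the required $c$.
\end{stepb}

\begin{stepb}
We show that $K_{V}\cdot M^{d-1}\leq0$, where $d=\dim V$.

A splitting $F^{e}_{*}\cO_{X}\to\cO_{X}$ induces a nonzero map $F^{e}_{*}(\cO_{X}/I^{[q]})\to\cO_{W}$.
Apply Step \ref{stepfilt} to $\cG=\cO_{X}$, and take the smallest term of the filtration on which this map is nonzero.
We obtain a nonzero map $F^{e}_{*}\cQ\to\cO_{W}$, which is then nonzero at $\eta$.
Hence we obtain a nonzero map $F^{e}_{*}\cE\to\cO_{V}$ with $\lambda(\cE)\geq-c$.
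It is $\cO_{V}$-linear because $V\to W$ is birational and $\cO_{V}$ is torsion-free.

Duality for $F^{e}$ on the smooth locus of $V$ gives a nonzero map $\cE\to\omega_{V}^{\otimes(1-q)}$ there.
So $(1-q)\mu(\omega_{V})\geq-c$.
Letting $e\to\infty$, we get $\mu(\omega_{V})\leq0$.
\end{stepb}

\begin{stepb}
Lemma \ref{lemcotangent} now applies to $V$.
For each graded piece $\cQ$ in Step \ref{stepfilt}, we have
$$\lambda(F^{e}_{*}\cQ)\geq\lambda(\nu_{*}F^{e}_{*}\cE)=\lambda(F^{e}_{*}\cE)\geq\frac{\lambda(\cG)-c}{q}-5n^{2}.$$
The sheaves $F^{e}_{*}\cQ$ are the graded pieces of a filtration of $F^{e}_{*}(\cG/I^{[q]}\cG)=F^{e}_{*}\cG\otimes\cO_{W}$.
\end{stepb}
The result follows from Lemma \ref{lemslope} (ii).
\end{proof}

Nefness in characteristic zero enters only through the next lemma.

\begin{lem}\label{lembounded}
Let $X$ be a normal complex projective variety, $L$ a nef Cartier divisor and $A$ a very ample divisor.
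Fix a model over $T$ on which $A$ is relatively very ample, and fix $b>0$.
Then there is a dense open subset $T_{b}\subset T$ with the following property.
If $s\in T_{b}$ is a closed point, $Z\subset X_{s}$ is a subvariety of $A_{s}$-degree at most $b$, and $\theta>0$ is rational, then some positive multiple of $(L_{s}+\theta A_{s})|_{Z}$ has a nonzero section.
\end{lem}

\begin{proof}
Subvarieties of degree at most $b$ in the geometric fibers have finitely many Hilbert polynomials (\cite{groth}).
So they are parametrized by an open subscheme $H$ of the relative Hilbert scheme, and $H$ is of finite type over $T$.
We remove from $T$ the closures of the images of those components of $H$ that do not dominate $T$.

Over the remaining open set, every $Z$ is a flat specialization of a subvariety in characteristic zero on which $L+\theta A$ is ample.
The assertion follows from upper semicontinuity of $h^{0}$.
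\end{proof}

\begin{thm}\label{thmnef}
Let $L$ be a nef Cartier divisor on a normal complex projective variety $X$, and fix a model over $T$.
Then there is a dense open subset $U\subset T$ such that $L_{s}$ is nef for every closed point $s\in U$ at which $X_{s}$ is globally $F$-regular.
\end{thm}

\begin{proof}
Put $n=\dim X$, which we may assume to be positive.
Choose a line bundle $A$ on the model such that $A$, $A+L$ and $A-L$ are very ample over $T$.
After shrinking $T$, all residue characteristics of closed points exceed $10n^{2}$.

Suppose that the theorem fails.
The scheme $T$ has only countably many closed subsets.
So there is a sequence of closed points $s_{i}$ such that
\begin{itemize}
\item
$X_{i}:=X_{s_{i}}$ is globally $F$-regular and $L_{i}:=L_{s_{i}}$ is not nef, and
\item
every proper closed subset of $T$ contains $s_{i}$ for only finitely many $i$.
\end{itemize}
Both conditions pass to subsequences.

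\begin{stepc}\label{stepmin}
We choose a minimal sequence of ideals.

Let $t_{i}\in(0,1)$ be the nef threshold of $L_{i}$ with respect to $A_{i}:=A_{s_{i}}$.
By Corollary \ref{corthreshold}, it is rational, and the contraction given by $L_{i}+t_{i}A_{i}$ has a fiber with a component $W_{i}$ of positive dimension.
We use Notation \ref{notefiber} for $W_{i}\subset X_{i}$, with the ample {\em Cartier} divisor
$$M_{i}=-\nu_{i}^{*}L_{i}\equiv t_{i}\,\nu_{i}^{*}A_{i}.$$

Consider ideals $J_{i}\subset I_{i}$, where $i$ runs over an infinite set of indices.
We call this sequence {\em admissible} if there is a positive integer $C$, independent of $i$, such that
$$J_{i}\otimes\cO_{X_{i}}(CA_{i})\text{ is globally generated}\quad\text{and}\quad\lambda(J_{i})\geq-C.$$
For example, the zero ideals form an admissible sequence.
For an admissible sequence, the number and the degrees of the irreducible components of the zero locus $V(J_{i})$ are bounded.
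This follows from B\'ezout's theorem (\cite[Example 12.3.1]{fulton}).

Put $u(J_{i})=(u_{n},\dots,u_{0})$, where $u_{j}$ is the number of $j$-dimensional components of $V(J_{i})$ containing $W_{i}$.
This vector is constant along a subsequence.
The lexicographic order on $\mathbb{Z}_{\geq0}^{n+1}$ is a well-order.
So we can fix an admissible sequence $(J_{i})$ for which $u(J_{i})$ is constant and as small as possible.

Let $C$ be a constant for this sequence.
Fix an integer $h$ with $h\geq h^{0}(X_{i},\cO_{X_{i}}(CA_{i}))$ for all $i$, and put
$$N=2(Ch+5n^{2}+1),\qquad C_{1}=Ch+2N+2,\qquad C'=C_{1}+n+1.$$
After dropping finitely many indices, we may apply Lemma \ref{lembounded} to every component of every $V(J_{i})$.
For each $i$, we will construct an ideal $J'_{i}$ such that
\begin{enumerate}
\item[(a)]
$J'_{i}\subset I_{i}$,
\item[(b)]
some component of $V(J_{i})$ containing $W_{i}$ is not contained in $V(J'_{i})$, and
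\item[(c)]
$\lambda(J'_{i})\geq-C'$, and $J'_{i}\otimes\cO_{X_{i}}(C'A_{i})$ is globally generated.
\end{enumerate}
\end{stepc}

\begin{stepc}
We construct $J'_{i}$.
Until the last step, we fix $i$ and omit it from the notation.
The integer $e$ will be large depending on $i$.
The symbol $O(1)$ denotes a quantity bounded independently of $e$, though not of $i$.

Let $P_{1},\dots,P_{l}$ be ideals of components of $V(J)$ containing $W$, with repetitions allowed, such that $P_{1}\cdots P_{l}\subset J$ at $\eta$.
Put $D=L+\frac{t}{2}A$.
By Lemma \ref{lembounded}, there is $m>0$ with $mt/2\in\mathbb{Z}$ such that $mD$ has a nonzero section on each $V(P_{r})$.
These data do not depend on $e$.

Let $\varphi\colon F^{e}_{*}\cO_{X}\to\cO_{X}$ be a splitting.
For an ideal $\mathfrak{d}$, we write $\varphi(\mathfrak{d})$ for the ideal $\varphi(F^{e}_{*}\mathfrak{d})$.
The condition $\varphi(\mathfrak{d})\subset I$ can be checked at $\eta$.
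The ideal $J$ is locally generated by $h$ elements, so $J^{hq}\subset I^{[q]}$ and $\varphi(J^{hq})\subset I$.
Let $a$ be the largest integer with $\varphi(J^{a})\not\subset I$, where $J^{0}=\cO_{X}$.
Then $0\leq a<hq$ and $\varphi(J^{a}P_{1}\cdots P_{l})\subset I$.

Let $r\geq1$ be the smallest index with $\varphi(J^{a}P_{1}\cdots P_{r})\subset I$.
Put
$$\fa=J^{a}P_{1}\cdots P_{r-1},\qquad P=P_{r},\qquad Z=V(P).$$
Then we have
\begin{equation}\label{eqa}
\varphi(\fa)\not\subset I,\qquad\varphi(\fa P)\subset I,\qquad\lambda(\fa)\geq-Chq+O(1).
\end{equation}

Take a nonzero section $f$ of $mD|_{Z}$, and put $j=\lceil Nq/m\rceil$.
Let $\fb\subset\cO_{X}$ be the ideal of the zero scheme of $f^{j}$ on $Z$.
There is an exact sequence
\begin{equation}\label{eqb}
0\to P\to\fb\to\cO_{Z}(-jmD)\to0.
\end{equation}
Since $-\nu^{*}D\equiv M/2$, we have $\lambda(\cO_{Z}(-jmD))=jm/2\geq Nq/2$.
We define
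$$J'=\varphi(\fa\fb).$$
\end{stepc}

\begin{stepc}
We prove (a) and (b).

The sheaf $\fa\fb/\fa P$ is a quotient of $\fa\otimes\cO_{Z}(-jmD)$.
By \eqref{eqa} and Lemma \ref{lempush},
$$\lambda\bigl(F^{e}_{*}(\fa\fb/\fa P)\bigr)\geq-Ch+\frac{N}{2}-5n^{2}+\frac{O(1)}{q}=1+\frac{O(1)}{q}.$$
This is positive for $e\gg0$.
By \eqref{eqa}, the map $F^{e}_{*}(\fa\fb)\to\cO_{W}$ induced by $\varphi$ factors through $F^{e}_{*}(\fa\fb/\fa P)$.
It is therefore zero, which proves (a).

At the generic point of $Z$, the ideal $\fb$ is trivial, so $J'$ agrees with $\varphi(\fa)$ there.
Since $P\subset I$, we have $\varphi(\fa)\not\subset P$ by \eqref{eqa}.
Thus $Z\not\subset V(J')$, which proves (b).
\end{stepc}

\begin{stepc}
We prove (c).

By \eqref{eqb}, we have $\lambda(\fb)\geq\min\{\lambda(P),0\}=O(1)$.
The ideal $J'$ is a quotient of $F^{e}_{*}(\fa\fb)$.
So \eqref{eqa} and Lemma \ref{lempush} give
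$$\lambda(J')\geq-Ch-5n^{2}+\frac{O(1)}{q}\geq-C'$$
for $e\gg0$.

Next, $J^{a}\otimes\cO_{X}(aCA)$ is globally generated and $a<hq$.
Hence $\fa\otimes\cO_{X}((Ch+1)qA)$ is globally generated for $e\gg0$.
The divisor
$$2mA-mD=m(A-L)+\Bigl(m-\frac{mt}{2}\Bigr)A$$
is basepoint-free, and $2jm\leq(2N+1)q$ for $e\gg0$.
So $(2N+1)qA-jmD$ is basepoint-free.
By Serre's theorems, $P\otimes\cO_{X}((2N+1)qA)$ is globally generated and has no $H^{1}$ for $e\gg0$.
Then \eqref{eqb} shows that $\fb\otimes\cO_{X}((2N+1)qA)$ is globally generated.

It follows that $\fa\fb$ is a quotient of a direct sum of copies of $\cO_{X}(-C_{1}qA)$.
Therefore $J'$ is a quotient of a direct sum of copies of $F^{e}_{*}\cO_{X}\otimes\cO_{X}(-C_{1}A)$.
For $e\gg0$, the sheaf $F^{e}_{*}\cO_{X}\otimes\cO_{X}((n+1)A)$ is $0$-regular by Serre vanishing, and hence it is globally generated.
This proves (c).
\end{stepc}

\begin{stepc}
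We restore the index $i$.
By (a) and (c), the sequence $(J_{i}+J'_{i})$ is admissible with constant $C'$.

By (b), some component of $V(J_{i})$ containing $W_{i}$ is not contained in $V(J'_{i})$.
Let $d_{i}$ be the largest dimension of such a component.
When $J_{i}$ is replaced by $J_{i}+J'_{i}$, the entries $u_{j}$ with $j>d_{i}$ stay the same, and $u_{d_{i}}$ decreases.
So $u(J_{i}+J'_{i})<u(J_{i})$.
After passing to a subsequence on which $u(J_{i}+J'_{i})$ is constant, this contradicts the choice in Step \ref{stepmin}.
\end{stepc}
Hence the sequence $(s_{i})$ does not exist.
\end{proof}

\begin{thm}\label{thmmain}
Let $X$ be a normal complex projective variety of dense globally $F$-regular type, and let $L$ be a nef Cartier divisor on $X$.
Then $L$ is semi-ample, and $H^{i}(X,\cO_{X}(L))=0$ for all $i>0$.
\end{thm}

\begin{proof}
Take a model $(\mathcal{X},\mathcal{L})$ over $T$.
By Theorem \ref{thmnef}, there is a closed point $s$ such that $X_{s}$ is globally $F$-regular and $L_{s}$ is nef.
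Theorem \ref{thmknown} (1) gives $H^{i}(X_{s},\cO_{X_{s}}(mL_{s}))=0$ for all $i>0$ and $m\geq0$.
The vanishing on $X$ follows by semicontinuity.

By Theorem \ref{thmgap}, there is $m>0$ such that $mL_{s}$ is basepoint-free.
By the vanishing and the base change theorem, the restrictions of sections of $\mathcal{L}^{\otimes m}$ span $H^{0}(X_{s},\cO_{X_{s}}(mL_{s}))$.
So the base locus of $\mathcal{L}^{\otimes m}$ misses the fiber over $s$.
Its image in $T$ is closed, and hence it also misses the generic fiber.
Thus $mL$ is basepoint-free.
\end{proof}

Global $F$-regularity cannot be weakened to $F$-splitting in Theorem \ref{thmmain}, as the following standard example shows.

\begin{exam}
Let $X$ be the blow-up of $\mathbb{P}^{2}$ at three very general points on each side of the coordinate triangle.
The toric splitting of $\mathbb{P}^{2}$ extends to blow-ups at smooth points of the triangle, so almost all reductions of $X$ are $F$-split.
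The strict transform $\Gamma$ of the triangle is an anticanonical cycle of $(-2)$-curves, so it is nef.
The line bundle $\cO_{\Gamma}(\Gamma)$ has degree zero on each component and is not torsion.
Hence $\Gamma$ is not semi-ample.
\end{exam}

\section{A criterion for Fano type}\label{sec5}

We begin with three direct consequences of Theorem \ref{thmmain}.

\begin{cor}\label{corcomplement}
Let $X$ be a normal complex projective variety of dense globally $F$-regular type.
\begin{enumerate}
\item[(1)]
Every face of $\overline{NE}(X)$ cut out by a nef Cartier divisor can be contracted by a morphism to a projective variety.
\item[(2)]
A Cartier divisor which is positive on every curve of $X$ is ample.
\item[(3)]
If $(X,B)$ is lc (resp.~klt) and $-(K_{X}+B)$ is nef, then there is $B'\geq B$ such that $(X,B')$ is lc (resp.~klt) and $K_{X}+B'\sim_{\mathbb{Q}}0$.
\end{enumerate}
\end{cor}

\begin{proof}
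For (1), take the contraction given by the divisor.
In (2), this contraction is finite.
For (3), choose $m\geq2$ such that $|-m(K_{X}+B)|$ is basepoint-free.
If $G$ is a general member, then $B'=B+\frac{1}{m}G$ has the required properties by Bertini's theorem.
\end{proof}

For the last theorem we need the following recent result.
If $(Y,\Delta)$ is a $\mathbb{Q}$-factorial projective klt pair over $\mathbb{C}$, then any $(K_{Y}+\Delta)$-MMP with scaling of an ample divisor terminates.
See \cite[Theorem 1.1]{hw} or \cite[Corollary 1.2]{huhuang}, and see \cite{openai} for the existence of minimal models.

\begin{thm}\label{thmfano}
A normal complex projective variety $X$ is of Fano type if and only if
\begin{itemize}
\item
$X$ is of dense globally $F$-regular type, and
\item
there is a klt pair $(X,B)$ such that $-(K_{X}+B)$ is nef.
\end{itemize}
\end{thm}

\begin{proof}
The two conditions are necessary by \cite[Theorem 1.2]{ss}.
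Assume that they hold.
By Corollary \ref{corcomplement} (3), we may assume $K_{X}+B\sim_{\mathbb{Q}}0$.

Let $(Y,B_{Y})\to(X,B)$ be a small $\mathbb{Q}$-factorialization (\cite[Corollary 1.4.3]{bchm}).
For a small rational number $\epsilon>0$, the pair $(Y,(1+\epsilon)B_{Y})$ is klt, and
$$K_{Y}+(1+\epsilon)B_{Y}\sim_{\mathbb{Q}}\epsilon B_{Y}\sim_{\mathbb{Q}}-\epsilon K_{Y}.$$
The MMP with scaling for this pair ends with a model $Y'$ on which $-K_{Y'}$ is nef.
By Theorem \ref{thmknown} (3), $Y'$ is of dense globally $F$-regular type.

By Theorem \ref{thmnef}, there is a globally $F$-regular reduction $Y'_{s}$ with $-K_{Y'_{s}}$ nef.
This divisor is big by Theorem \ref{thmknown} (2).
With $n=\dim X$, we obtain
$$(-K_{Y'})^{n}=(-K_{Y'_{s}})^{n}>0.$$
So $-K_{Y'}$ is big.
The MMP preserves the sections of sufficiently divisible multiples of $-K_{Y}$, so $B_{Y}$ is big.

We can therefore write $B\sim_{\mathbb{Q}}H+E$, where $H$ is an ample $\mathbb{Q}$-divisor on $X$ and $E\geq0$.
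Put $\Delta=(1-\delta)B+\delta E$ for a small rational number $\delta>0$.
Then $K_{X}+\Delta\sim_{\mathbb{Q}}-\delta H$, and $(X,\Delta)$ is klt, as one checks on $Y$.
Thus $X$ is of Fano type.
\end{proof}

\end{document}
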